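\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Normal almost contact $5$-manifolds]
{Normal almost contact structures on simply connected $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

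\begin{abstract}
Using automorphisms of rational surfaces, we show that every almost contact structure on a closed simply connected $5$-manifold is homotopic to a normal one. Hence the product of such a manifold with a circle, an odd-dimensional sphere or a second such manifold is complex whenever it is almost complex.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An {\it almost contact structure} on a manifold $M$ consists of an endomorphism $\varphi$ of $TM$, a vector field $R$ and a $1$-form $\eta$ with $\eta(R)=1$ and $\varphi^2=-1+\eta\otimes R$. It defines an almost complex structure on $\bR\times M$ by $J\partial_s=R$ and $J|_{\ker\eta}=\varphi$, and it is called {\it normal} if $J$ is integrable \cite{SH}.

Yau \cite[Problem 52]{Yau} asked whether every closed almost complex manifold of dimension at least $6$ is complex. The odd-dimensional counterpart of this problem asks which almost contact manifolds have a normal structure. The two are linked by Morimoto's theorem that a product of two normal almost contact manifolds is complex \cite{Mor}. In dimension $3$, normality is a severe topological restriction \cite{Gei97}. We prove that on simply connected $5$-manifolds it is no restriction at all.

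\begin{thm}\label{thm:main}
Let $M$ be a closed simply connected smooth $5$-manifold. Then every almost contact structure on $M$ is homotopic to a normal one. In particular, $M$ has a normal almost contact structure if and only if $W_3(M)=0$.
\end{thm}

This answers Yau's question for the following manifolds.

\begin{cor}\label{cor:main}
Let $M$ and $M'$ be closed simply connected $5$-manifolds.
\begin{enumerate}
\item[(i)] Every almost complex structure on $S^1\times M$ is homotopic to an integrable one.
\item[(ii)] For $k\ge 0$, the manifold $S^{2k+1}\times M$ is complex if and only if it is almost complex, and this holds if and only if $W_3(M)=0$.
\item[(iii)] The $10$-manifold $M\times M'$ is complex if and only if it is almost complex, and this holds if and only if $W_3(M)=W_3(M')=0$.
\end{enumerate}
\end{cor}

Geiges \cite{Gei91} proved the analogue of Theorem \ref{thm:main} for contact structures. The standard examples of normal structures on simply connected $5$-manifolds are Sasakian manifolds and Seifert bundles over complex orbifolds (cf.\ \cite[Chapter 10]{BG}, and see \cite{Man} for further constructions). Such structures also underlie the complex structures of Calabi--Eckmann \cite{CE} and Brieskorn--Van de Ven \cite{BV}. They come with fixed point free circle actions, and Koll\'ar \cite{Kol} showed that such an action constrains the torsion of $H_2(M,\bZ)$. For instance, none exists if $H_2(M,\bZ)\simeq(\bZ/p)^2\oplus(\bZ/p^2)^2$ for a prime $p$. To our knowledge, it was open whether $S^1\times M$ is complex for these $M$.

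Yau's problem has recently seen much progress. A complex structure on $S^6$ was found in \cite{Alp} (see Engel \cite{Eng}), and Gao--Tang--Yan \cite{GTY} treated many products with $S^4$. The work closest to ours is \cite{K3}, where complex structures on $S^6$ and on connected sums of copies of $S^3\times S^3$ are built from a K3 automorphism of positive entropy. That construction replaces an elliptic curve with flat normal bundle, and our Proposition \ref{prop:surgery} is a replacement of the same kind. Its local model is the wall crossing of Bosio--Meersseman \cite{BM}. Gluing by a surface automorphism of infinite order was used earlier to produce non-K\"ahler manifolds by Magn\'usson \cite{Mag} and Hashimoto--Sano \cite{HS}.

Two ingredients are new here. We perform the replacement at a singular point, obtained by contracting the anticanonical curve of one of McMullen's rational surfaces \cite{McM}. This removes the canonical class from the homology and lets us use surfaces of arbitrarily large Picard number. We also show that automorphisms of these surfaces produce all the required torsion groups. Our method does not treat general fundamental groups or dimensions, so Yau's problem itself remains open.

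\subsection{Sketch of the construction}

Given a finite abelian group $G$, we choose a suitable element $w$ of the Weyl group $W_n$. It is induced by an automorphism $g$ of a blow-up $S$ of $\bP^2$ at $n$ points of a cuspidal cubic. Contracting the strict transform $C$ of the cubic gives a surface $Y$ with one singular point $p$. Near $p$, the surface $Y$ is a weighted homogeneous cone and $g$ is an irrational rotation of the cone (Proposition \ref{prop:cone}).

The mapping torus of $g\colon Y\to Y$ is a normal almost contact manifold away from the circle through $p$. We cut out a neighborhood of this circle and insert $\Sigma\times D^2$, where $\Sigma$ is the link of $p$. The normal structure extends (Proposition \ref{prop:surgery}). The result is an open book with page $S\setminus C$. It is simply connected, and our choice of $w$ makes its second homology $G\oplus G$ (Claim \ref{claim:homology}). Further surgeries on circles in $\Sigma$ give any second Betti number and any first Chern class (Claim \ref{claim:chern}). Barden's classification then identifies the manifold.

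\subsection{Notations}

Homology has integer coefficients unless stated otherwise. The class $W_3(M)\in H^3(M)$ is the Bockstein of $w_2(M)$, so it vanishes exactly when $w_2(M)$ has an integral lift. The first Chern class of an almost contact structure is that of $(\ker\eta,\varphi)$.

Let $\bZ^{1,n}$ be the lattice with orthogonal basis $e_0,\dots,e_n$, where $e_0^2=1$ and $e_i^2=-1$ for $i>0$. Put $k_n:=-3e_0+e_1+\dots+e_n$ and $E_n:=k_n^{\perp}$. The vectors
\[
e_0-e_1-e_2-e_3,\quad e_1-e_2,\quad\dots,\quad e_{n-1}-e_n
\]
form a basis of $E_n$ and are called {\it simple roots}. Their reflections $r_\alpha(x):=x+(x\cdot\alpha)\alpha$ generate $W_n$, and their images under $W_n$ are the {\it roots}. For $n\ge10$, the lattice $E_n$ has signature $(1,n-1)$ and $W_n$ preserves each half of its positive cone. For $w\in W_n$ we set
\[
A(w):=E_n/(w-1)\bZ^{1,n}.
\]

\section{Preliminaries}

We shall describe normal structures through the complex manifold $\bR\times M$.

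\begin{defn}
A {\it cylinder} is a reduced Hausdorff complex space $Z$ with a holomorphic action $\Phi$ of $\bC$ and a proper continuous function $s\colon Z\to\bR$, smooth on the regular locus, such that
\begin{equation}\label{eq:height}
s\circ\Phi_z=s+\re z\qquad(z\in\bC).
\end{equation}
Its {\it base} is the compact space $Z/\bR\simeq s^{-1}(0)$.
\end{defn}

\begin{lem}\label{lem:cylinder}
The base $M$ of a smooth cylinder $Z$ has a normal almost contact structure with first Chern class $c_1(Z)|_M$.
\end{lem}

\begin{proof}
The real part of the action identifies $Z$ with $\bR\times M$, and the complex structure $J$ is invariant under translation. The field $R:=J\partial_s$ generates the imaginary part of the action, so it is tangent to $M$ by (\ref{eq:height}). For $X\in TM$, put $\eta(X):=-ds(JX)$ and $\varphi X:=JX+\eta(X)\partial_s$. This is an almost contact structure, and it induces $J$.
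\end{proof}

The next theorem collects the topology which we need.

\begin{thm}\label{thm:topology}
Let $M$ and $M'$ be closed oriented simply connected $5$-manifolds.
\begin{enumerate}
\item[(i)] {\rm(\cite{Sma}, \cite{Bar})} If $W_3(M)=0$, then the linking form on the torsion subgroup of $H_2(M)$ is alternating. This subgroup is therefore of the form $G\oplus G$, and it determines the linking form up to isometry.
\item[(ii)] {\rm(\cite[Theorem 2.2]{Bar})} Every isomorphism $H_2(M)\to H_2(M')$ which preserves the linking form and $w_2$ is induced by an orientation preserving diffeomorphism.
\item[(iii)] {\rm(\cite{Gei91})} $M$ has an almost contact structure if and only if $W_3(M)=0$. Two almost contact structures which induce the same orientation are homotopic if and only if their first Chern classes agree.
\end{enumerate}
\end{thm}

Our automorphisms are provided by a theorem of McMullen.

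\begin{thm}\label{thm:mcmullen}{\rm(\cite[Section 7]{McM})}
Let $n\ge10$ and $w\in W_n$. Let $v\in E_n\otimes\bC$ be an eigenvector of $w$ with eigenvalue $\delta$, and assume that $v\cdot\alpha\ne0$ for all roots $\alpha$. Then there are a blow-up $S$ of $\bP^2$ at $n$ distinct smooth points of a cuspidal cubic and an automorphism $g$ of $S$ which induces $w$ on $H_2(S)=\bZ^{1,n}$. Moreover, $g$ preserves the strict transform $C$ of the cubic, and acts on $\Pic^0(C)\simeq\bC$ as multiplication by $\delta^{\pm1}$.
\end{thm}

We also use the following two results.

\begin{thm}\label{thm:dense}{\rm(\cite{BH})}
For $n\ge10$, the group $W_n$ is Zariski dense in the orthogonal group of $E_n\otimes\bC$.
\end{thm}

\begin{thm}\label{thm:linear}{\rm(\cite{Rus}, \cite{Rai})}
Let $F$ be a germ of biholomorphism of $(\bC^N,0)$ with linear part $\mathrm{diag}(\mu_1,\dots,\mu_N)$. Assume that there are $c,K>0$ such that, for all $j$ and all multi-indices $Q$ with $|Q|\ge2$, the number $|\mu^Q-\mu_j|$ is either zero or at least $c|Q|^{-K}$. If $F$ is formally linearizable, then it is holomorphically linearizable.
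\end{thm}

\section{Construction of normal almost contact $5$-manifolds}

\subsection{Weyl group elements with prescribed cokernel}

We begin with an algebraic form of the plumbing of open books. In the next lemma, images are taken on $\bZ^{1,n}$ and the direct sum need not be orthogonal.

\begin{lem}\label{lem:sum}
Let $\Lambda_1\oplus\dots\oplus\Lambda_l$ be a primitive sublattice of $\bZ^{1,n}$, and let $w_1,\dots,w_l$ be isometries of $\bZ^{1,n}$ with $\im(w_j-1)\subset\Lambda_j$. Then
\[
\im(w_1\cdots w_l-1)=\bigoplus_j\im(w_j-1).
\]
\end{lem}

\begin{proof}
By induction we may assume $l=2$. The identity $w_1w_2-1=(w_1-1)w_2+(w_2-1)$ gives the inclusion $\subset$.

For the converse, observe that $w_j$ fixes $\Lambda_j^\perp$. Thus $(w_j-1)x$ depends only on the linear form which $x$ defines on $\Lambda_j$. Let $x,y\in\bZ^{1,n}$. Since $\bZ^{1,n}$ is unimodular and $\Lambda_1\oplus\Lambda_2$ is primitive, some $z\in\bZ^{1,n}$ defines the same form as $y$ on $\Lambda_2$ and the same form as $x-(w_2-1)y$ on $\Lambda_1$. Then $w_2z=z+(w_2-1)y$ agrees with $x$ on $\Lambda_1$. Hence $(w_1w_2-1)z=(w_1-1)x+(w_2-1)y$.
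\end{proof}

\begin{prop}\label{prop:weyl}
Let $G$ be a finite abelian group. Then there are $n\ge11$ and $w\in W_n$ such that $A(w)\simeq G\oplus G$, the characteristic polynomial of $w$ on $E_n$ is irreducible over $\bQ$, and this polynomial has a zero of modulus $1$ which is not a root of unity.
\end{prop}

\begin{proof}
We first arrange the cokernel, and then remove cyclotomic factors.

\begin{claim}\label{claim:cokernel}
There are $n\ge11$ and $w\in W_n$ with $A(w)\simeq G\oplus G$.
\end{claim}

\begin{proof}[Proof of Claim]
Write $G=\bigoplus_{j=1}^l\bZ/a_j$ with $l\ge2$ and $a_j\ge1$, and put $n:=7+2l$. Consider
\[
\alpha_j:=e_7-e_{6+2j},\qquad \beta_j:=3e_0-e_1-\dots-e_6-2e_7-e_{7+2j}.
\]
After a permutation of $e_1,\dots,e_n$, each of these is a vector of square $-2$ in $E_8$, so they are roots. We have $\alpha_j\cdot\beta_j=2$. The coefficients of $e_8,\dots,e_n$ show that the $\alpha_j$, the $\beta_j$ and the seven simple roots of $E_7$ together form a basis of $E_n$.

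Put $f_j:=\alpha_j+\beta_j$ and $t_j:=r_{\alpha_j}r_{\beta_j}$. Induction on $a$ gives
\[
t_j^a(x)=x+a(x\cdot f_j)\alpha_j+a\bigl(x\cdot\beta_j+(a-1)\,x\cdot f_j\bigr)f_j.
\]
The pair $(x\cdot f_j,x\cdot\beta_j)$ takes all values in $\bZ^2$, so $\im(t_j^a-1)=a(\bZ\alpha_j\oplus\bZ\beta_j)$. Also $\im(r_\alpha-1)=\bZ\alpha$ for each root $\alpha$. Let $w$ be the product of the seven simple reflections of $E_7$ and of $t_1^{a_1},\dots,t_l^{a_l}$. Lemma \ref{lem:sum} gives $A(w)\simeq\bigoplus_j(\bZ/a_j)^2$.
\end{proof}

Let $w\in W_n$ be any element with $A(w)$ finite, where $n\ge11$. Then $w$ fixes no non-zero vector of $E_n\otimes\bR$, so it is a loxodromic isometry. That is, it has simple eigenvalues $\lambda>1$ and $\lambda^{-1}$, and its other $n-2$ eigenvalues have modulus $1$.

Extend $w$ to $\bZ^{1,n+1}$ by fixing $e_{n+1}$. For $x\in W_ne_n$, the vector $\gamma:=x-e_{n+1}$ is a root, and $E_{n+1}=E_n\oplus\bZ\gamma$. By Lemma \ref{lem:sum}, the element $w':=wr_\gamma\in W_{n+1}$ satisfies $A(w')\simeq A(w)$.

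Let $x_0$ be the orthogonal projection of $x$ to $E_n\otimes\bQ$. It lies on the irreducible affine quadric
\[
\mathcal Q:=\{y\in E_n\otimes\bC\mid y^2=(n-10)/(9-n)\},
\]
and the possible $x_0$ are Zariski dense in $\mathcal Q$ by Theorem \ref{thm:dense}. The vector $\gamma-x_0$ is independent of $x$, orthogonal to $E_n$ and fixed by $w$. For a root of unity $\epsilon\neq1$, put $d(w,\epsilon):=\dim_\bC\ker(w-\epsilon)$. Since $w'-w$ has rank one, we always have $d(w',\epsilon)\le d(w,\epsilon)+1$.

\begin{claim}\label{claim:generic}
For $x_0$ in a non-empty Zariski open subset of $\mathcal Q$ depending on $\epsilon$, the following hold.
\begin{enumerate}
\item[(i)] If $d(w,\epsilon)>0$, then $d(w',\epsilon)=d(w,\epsilon)-1$.
\item[(ii)] If $d(w,\epsilon)=0$ and $\epsilon\ne-1$, then $d(w',\epsilon)=0$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
The equation $w'v=\epsilon v$ reads
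\begin{equation}\label{eq:eigen}
(w-\epsilon)v=-(v\cdot\gamma)\,w\gamma.
\end{equation}

\noindent(i) The spaces $\ker(w-\epsilon^{\pm1})$ are non-zero subspaces of $E_n\otimes\bC$. As $\mathcal Q$ lies in no hyperplane, $\gamma$ is orthogonal to neither of them for general $x_0$. Then $w\gamma$ is not in $\im(w-\epsilon)=\ker(w-\epsilon^{-1})^\perp$. So the solutions of (\ref{eq:eigen}) form the hyperplane $\ker(w-\epsilon)\cap\gamma^\perp$ of $\ker(w-\epsilon)$.

\noindent(ii) Put $B:=(w-\epsilon)^{-1}w$. If (\ref{eq:eigen}) has a non-zero solution, then $B\gamma\cdot\gamma=-1$. It therefore suffices to see that $By\cdot y$ is not constant on $\mathcal Q$. If it were, it would be a multiple of $y^2$ by homogeneity. The sum of $B$ and its adjoint $(1-\epsilon w)^{-1}$ would then be a scalar on $E_n\otimes\bC$. On an eigenvector of $w$ with eigenvalue $\nu$, this sum acts by
\[
\frac1{1-\epsilon\nu^{-1}}+\frac1{1-\epsilon\nu}=1+\frac{1-\epsilon^2}{1+\epsilon^2-\epsilon(\nu+\nu^{-1})}.
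\]
Since $\epsilon^2\ne1$, the value for $\nu=\lambda$ differs from the values for $|\nu|=1$. So the sum is not a scalar.
\end{proof}

Only finitely many roots of unity have degree at most $n+1$ over $\bQ$, so we can choose $x$ to satisfy Claim \ref{claim:generic} for all of them. Replace $w$ by $w'$ and repeat. After finitely many steps, we have $d(w,\epsilon)=0$ for $\epsilon\ne-1$ and $d(w,-1)\le1$. If $d(w,-1)=1$, we take one more step. Then no eigenvalue of $w$ on $E_n$ is a root of unity.

By Kronecker's theorem, an irreducible factor of the characteristic polynomial which does not vanish at $\lambda$ would be cyclotomic. Hence the polynomial is irreducible, and any of its $n-2$ zeros of modulus $1$ is as required.
\end{proof}

\subsection{The singular surface}\label{subsec:surface}

Fix $w$ as in Proposition \ref{prop:weyl}, an eigenvalue $\delta$ of modulus $1$, and an eigenvector $v\in E_n\otimes\bC$ for $\delta$. The space $v^\perp\cap(E_n\otimes\bQ)$ is a proper $w$-invariant subspace, so it is zero by irreducibility. Thus Theorem \ref{thm:mcmullen} gives $S$, $C$ and $g$.

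On the normalization of $C$, the map $g$ fixes the point over the cusp. Its multiplier there is $\mu=\delta^{\pm1}$. Since $C^2=9-n<0$, Grauert's criterion \cite{Gra} contracts $C$ to a point $p$ of a normal compact complex surface $Y$, and $g$ descends to $Y$. Let $\omega$ be a meromorphic $2$-form on $S$ with divisor $-C$. It is holomorphic and nowhere zero on $Y\setminus\{p\}$.

Favre--Ruggiero \cite{FR} showed that a normal surface singularity with a contracting automorphism is weighted homogeneous. We need a similar statement for the rotation $g$. Related rotation domains on smooth rational surfaces were studied by Bedford--Kim \cite{BK}.

\begin{prop}\label{prop:cone}
There are positive integers $m_1,\dots,m_N$, an affine surface $V\subset\bC^N$ invariant under the $\bC^*$-action $t\cdot\xi:=(t^{m_1}\xi_1,\dots,t^{m_N}\xi_N)$, and an isomorphism of germs $(Y,p)\simeq(V,0)$ such that:
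\begin{enumerate}
\item[(i)] $g$ corresponds to $\xi\mapsto\mu\cdot\xi$;
\item[(ii)] $V\setminus\{0\}$ is smooth, and $\omega$ extends to a nowhere zero $2$-form on it with $t^*\omega=t^{-1}\omega$ for all $t\in\bC^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Three blow-ups over the cusp turn $C$ into a normal crossing curve $D+D_1+D_2+D_3$. Here $D$ is the last exceptional curve, and the $D_i$ are disjoint, each meeting $D$ transversally once. Their self-intersections are $-3$, $-2$ and $3-n$, with $D_3$ the strict transform of $C$. The lift of $g$ fixes three points of $D\simeq\bP^1$, so it fixes $D$ pointwise. It acts on the normal bundle of $D$ by a constant. Looking at $D_3$, we see that this constant is $\mu$.

The form $\omega$ has order $4-6=-2$ along $D$, since $D$ has discrepancy $4$ over $S$ and multiplicity $6$ in the pull-back of $C$. As $g^*\omega$ is a constant multiple of $\omega$, we get
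\begin{equation}\label{eq:omega}
g^*\omega=\mu^{-1}\omega.
\end{equation}

\begin{claim}\label{claim:diagonal}
Let $\fm\subset\cO_{Y,p}$ be the maximal ideal. For every $k$, the action of $g^*$ on $\fm/\fm^k$ is diagonalizable, and its eigenvalues are positive powers of $\mu$.
\end{claim}

\begin{proof}[Proof of Claim]
Put $I_j:=\{f\in\cO_{Y,p}\mid\ord_Df\ge j\}$, so that $I_1=\fm$. On $I_j/I_{j+1}$, the map $g^*$ is multiplication by $\mu^j$. These numbers are distinct, so $g^*$ is diagonalizable on $\fm/I_j$.

Intersecting the divisor of $f\in I_j$ with $D_i$ gives $\ord_{D_i}f\ge j/|D_i^2|$. Hence, for large $j$, the elements of $I_j$ vanish to high order on the whole exceptional curve over $p$. By the theorem on formal functions, $I_j\subset\fm^k$ for large $j$. So $\fm/\fm^k$ is a quotient of $\fm/I_j$.
\end{proof}

Let $\mu^{m_1},\dots,\mu^{m_N}$ be the eigenvalues on $\fm/\fm^2$, and fix $k>\max m_i$. By Claim \ref{claim:diagonal}, the ideal $\fm$ has generators $f_1,\dots,f_N$ with $g^*f_i\equiv\mu^{m_i}f_i$ modulo $\fm^k$. They embed $(Y,p)$ in $(\bC^N,0)$, and $g$ is the restriction of a germ $F$ with components
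\[
F_i(\xi)=\mu^{m_i}\xi_i+O(|\xi|^k).
\]
If $|Q|\ge k$, then $\sum_jQ_jm_j>m_i$. So there are no resonances in degrees $\ge k$, and $F$ is formally linearizable.

The algebraic number $\mu$ is not a root of unity. By Baker's theorem \cite[Theorem 3.1]{Bak}, there are $c,K>0$ with $|\mu^l-1|\ge c|l|^{-K}$ for all integers $l\ne0$. Thus Theorem \ref{thm:linear} applies, and after a change of coordinates $F(\xi)=\mu\cdot\xi$.

The ideal of $(Y,p)$ is invariant under $F$. Its image in each space of jets is therefore spanned by weighted homogeneous polynomials. By Krull's intersection theorem, the ideal contains the weighted homogeneous components of all its elements. These components define $V$, and (i) follows.

The action moves every point of $V$ arbitrarily close to $0$, so $V\setminus\{0\}$ is smooth. The powers of $\mu$ are dense in the unit circle, so (\ref{eq:omega}) gives $t^*\omega=t^{-1}\omega$ near $0$ for $|t|=1$. By analytic continuation this holds for $0<|t|\le1$, and the same formula extends $\omega$ to $V\setminus\{0\}$.
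\end{proof}

\subsection{Surgery along an orbit}

\begin{defn}\label{defn:chart}
Let $O$ be an orbit of a cylinder $Z$. A {\it linear chart} at $O$ is an equivariant biholomorphism from an invariant neighborhood of $O$ onto an invariant neighborhood of $\{0\}\times\bC^*$ in $V\times\bC^*$, which sends $O$ to $\{0\}\times\bC^*$. Here the action is
\[
\Phi_z(\xi,\tau)=(e^{b_1z}\xi_1,\dots,e^{b_Nz}\xi_N,\ e^{\beta z}\tau)
\]
for real numbers $b_j,\beta$ with $b_j\beta<0$ for all $j$, and $V\subset\bC^N$ is an invariant affine surface which is smooth outside $0$.
\end{defn}

We write $\Sigma:=\{\xi\in V\mid|\xi|=1\}$ for the link. It is smooth, because the real part of the action is transverse to the unit sphere.

\begin{prop}\label{prop:surgery}
Let $Z$ be a cylinder which is smooth outside an orbit $O$ with a linear chart. Then $Z\setminus O$ is an invariant open subset of a smooth cylinder $Z'$ with the following properties.
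\begin{enumerate}
\item[(i)] The complement of $Z\setminus O$ is a divisor $H$. The chart extends to an equivariant identification of a neighborhood of $H$ with a neighborhood of $\{\tau=0\}$ in $(V\setminus\{0\})\times\bC$.
\item[(ii)] The base of $Z'$ is obtained from that of $Z$ by replacing a neighborhood $\Cone(\Sigma)\times S^1$ of $O/\bR$ with $\Sigma\times D^2$, in such a way that $H/\bR=\Sigma\times\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
Replacing $(\Phi_z,s)$ by $(\Phi_{-z},-s)$ if necessary, we may assume $b_j<0<\beta$. Define smooth functions $s_\tau$ on $\bC^*$ and $s_\xi$ on $V\setminus\{0\}$ by
\[
s_\tau:=\beta^{-1}\log|\tau|,\qquad \sum_j|\xi_j|^2e^{-2b_js_\xi}=1.
\]
Both satisfy (\ref{eq:height}), so $\rho:=s_\xi-s_\tau$ is $\Phi$-invariant. It extends continuously, with value $+\infty$, to the points where exactly one of $\xi$ and $\tau$ vanishes. For $a\in\bR$, put
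\[
U_a:=\{\rho>a\}\subset V\times\bC^*,\qquad U'_a:=\{\rho>a\}\subset(V\setminus\{0\})\times\bC.
\]
The sets $U_a$ form a fundamental system of invariant neighborhoods of $O$. Fix $a$ such that $U_{a-1}$ lies in the chart. Let $Z'$ be the union of $Z\setminus O$ and $U'_a$, glued along $U_a\setminus O=U'_a\setminus\{\tau=0\}$. The function $\rho$ separates the points of $H:=\{\tau=0\}$ from those of $Z\setminus O$, so $Z'$ is Hausdorff. The action extends to $Z'$, and (i) holds.

In $V\times\bC^*$, each $\bR$-orbit meets $\{|\tau|=1\}$ exactly once. So the quotient of $\{\rho\ge a+1\}$ by $\bR$ is $\{s_\xi\ge a+1\}\times S^1=\Cone(\Sigma)\times S^1$. In $(V\setminus\{0\})\times\bC$, each $\bR$-orbit meets $\Sigma\times\bC$ exactly once, and the corresponding quotient is $\Sigma\times\{|\tau|\le e^{-\beta(a+1)}\}$. The two boundaries are identified by $\Phi_{-(a+1)}$, which respects the product decompositions. This proves (ii), and shows that $Z'/\bR$ is compact.

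It remains to find a function on $Z'$ satisfying (\ref{eq:height}). Let $\widetilde\max$ be a smooth function on $\bR^2$ such that $\widetilde\max(x+c,y+c)=\widetilde\max(x,y)+c$, and which equals $\max(x,y)$ for $|x-y|\ge1$. The invariant function $s-s_\tau$ is bounded on $U_a$. For a large constant $L$, the function
\[
s':=\widetilde\max(s,\ s_\xi-L)
\]
therefore equals $s$ where $a<\rho<a+1$, and equals $s_\xi-L$ where $\rho$ is large. Hence it extends smoothly to $Z'$. It satisfies (\ref{eq:height}), and it is proper because $Z'/\bR$ is compact.
\end{proof}

\subsection{Construction of the examples}

We are now in a position to realize all the invariants.

\begin{thm}\label{thm:examples}
Let $G$ be a finite abelian group, let $b\ge0$, and let $d_1,\dots,d_b$ be non-negative integers. Then there is a closed simply connected normal almost contact $5$-manifold $M$ with $H_2(M)\simeq\bZ^b\oplus G\oplus G$ whose first Chern class is $(-d_1,\dots,-d_b)$ in some basis of $H^2(M)$.
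\end{thm}

\begin{proof}
Take $w$ from Proposition \ref{prop:weyl}, and $S,C,Y,g,V$ from Section \ref{subsec:surface}.

\smallskip
\noindent{\bf (Construction of $Z_1$)}
Let $Z_0$ be the quotient of $Y\times\bC$ by $(y,\zeta)\mapsto(g(y),\zeta+i)$. With translation in $\zeta$ and $s:=\re\zeta$, it is a cylinder whose base is the mapping torus of $g\colon Y\to Y$. It is smooth outside the orbit $O$ through $p$.

Write $\mu=e^{i\theta}$ with $\theta>0$. By Proposition \ref{prop:cone}, a $g$-invariant neighborhood of $p$ is identified with the intersection of $V$ and a small ball. For $y$ in this neighborhood, put
\[
\xi:=e^{-\theta\zeta}\cdot y,\qquad\tau:=e^{2\pi\zeta}.
\]
Two points $(y,\zeta)$ have the same $(\xi,\tau)$ exactly when they have the same image in $Z_0$. The action becomes
\begin{equation}\label{eq:action}
\Phi_z(\xi,\tau)=(e^{-\theta z}\cdot\xi,\ e^{2\pi z}\tau).
\end{equation}
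So $(\xi,\tau)$ is a linear chart at $O$. Proposition \ref{prop:surgery} gives a smooth cylinder $Z_1$ with a divisor $H\simeq V\setminus\{0\}$. Let $M_1$ be its base.

\begin{claim}\label{claim:homology}
\begin{enumerate}
\item[(i)] $M_1$ is simply connected.
\item[(ii)] $H_1(\Sigma)$ is finite and $H_2(M_1)\simeq A(w)\simeq G\oplus G$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
Let $P$ be the complement in $Y$ of an invariant open cone neighborhood of $p$. It is a deformation retract of $S\setminus C$, with connected boundary $\Sigma$. We have $M_1=T\cup(\Sigma\times D^2)$, where $T$ is a $P$-bundle over $S^1$ with boundary $\Sigma\times S^1$. Its monodromy $h$ is the identity on $\Sigma$. For a suitable orientation of $S^1$, it is freely isotopic to $g|_P$.

\noindent(i) Since $S$ is simply connected and $C$ is irreducible, $\pi_1(S\setminus C)$ is normally generated by one meridian of $C$. An exceptional curve of $S\to\bP^2$ is a sphere which meets $C$ transversally in one point, so this meridian is trivial. Hence $\pi_1(P)=1$ and $\pi_1(T)=\bZ$. A generator is a circle $\{\mathrm{pt}\}\times S^1$ in the boundary, and it bounds a disc in $\Sigma\times D^2$.

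\noindent(ii) The curve $C$ is homeomorphic to $S^2$ and has class $-k_n$. So duality and excision give
\[
H_2(P)\simeq H^2(S,C)\simeq E_n,\qquad H_2(P,\Sigma)\simeq H_2(S,C)\simeq\bZ^{1,n}/\bZ k_n.
\]
As $k_n^2\ne0$, the natural map $H_2(P)\to H_2(P,\Sigma)$ is injective with finite cokernel. This cokernel is $H_1(\Sigma)$, and therefore $H_2(\Sigma)=0$.

The Wang sequence gives $H_2(T)=E_n/(w-1)E_n$. The map $H_1(\Sigma\times S^1)\to H_1(T)\oplus H_1(\Sigma\times D^2)$ is injective. By the Mayer--Vietoris sequence, $H_2(M_1)$ is thus the quotient of $H_2(T)$ by the classes $\partial\Delta\times S^1$, where $\Delta$ runs over the relative $2$-cycles of $(P,\Sigma)$.

Transporting $\Delta$ once around $S^1$ shows that $\partial\Delta\times S^1$ is homologous in $T$ to the absolute cycle $\pm(h(\Delta)-\Delta)$. If $x\in\bZ^{1,n}$ represents $\Delta$, then $h(\Delta)-\Delta$ and $(w-1)x$ have the same image in $H_2(P,\Sigma)$. So they are equal in $H_2(P)=E_n$. We conclude that $H_2(M_1)=E_n/(w-1)\bZ^{1,n}$.
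\end{proof}

\noindent{\bf (Construction of $Z$)}
The $\bC^*$-action on $V\setminus\{0\}$ is proper, and it is effective by Proposition \ref{prop:cone}(ii). So a general orbit is free and has an invariant neighborhood $\mathbb D\times\bC^*$, where $\mathbb D$ is a disc. Let $(u,t)$ be the coordinates on it. By (\ref{eq:action}) and Proposition \ref{prop:cone}(ii), near the corresponding part of $H$ we have
\begin{equation}\label{eq:local}
\Phi_z(u,t,\tau)=(u,e^{-\theta z}t,e^{2\pi z}\tau),\qquad\omega=\psi(u)\,t^{-2}\,du\wedge dt,
\end{equation}
with $\psi$ nowhere zero.

Choose distinct points $u_1,\dots,u_b\in\mathbb D$, and let $O_j\subset H$ be the orbit $\{u=u_j,\ \tau=0\}$. Near $O_j$, put
\[
\xi'_1:=(u-u_j)\,t^{-d_j-2},\qquad\xi'_2:=\tau,\qquad\tau':=t.
\]
This is a linear chart with $\bC^2$ in place of $V$. Its exponents are $b_1=(d_j+2)\theta$, $b_2=2\pi$ and $\beta=-\theta$. We apply Proposition \ref{prop:surgery} in small disjoint invariant neighborhoods of $O_1,\dots,O_b$, and obtain a smooth cylinder $Z$ with new divisors $H'_1,\dots,H'_b$. Let $M$ be its base and $\Sigma_j:=H'_j/\bR\simeq S^3$. By Lemma \ref{lem:cylinder}, $M$ is a normal almost contact manifold.

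\begin{claim}\label{claim:chern}
\begin{enumerate}
\item[(i)] $M$ is simply connected, $H_2(M)\simeq\bZ^b\oplus G\oplus G$, and the classes $[\Sigma_j]$ form a basis of $H^2(M)$.
\item[(ii)] $c_1(Z)|_M=-\sum_jd_j[\Sigma_j]$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim]
(i) The manifold $M\setminus\bigcup_j\Sigma_j$ is the complement of $b$ circles in $M_1$. These have codimension $4$, so the complement has the same $\pi_1$ and $H_2$ as $M_1$. In particular $\pi_1(M)=1$. The Thom isomorphism and $H_1(\Sigma_j)=0$ give an exact sequence
\[
0\to H_2(M_1)\to H_2(M)\to\bZ^b\to0,
\]
where the map to $\bZ^b$ records the intersection numbers with the $\Sigma_j$. This proves (i).

\noindent(ii) By Claim \ref{claim:homology}, we have $H^2(Z_1)=0$. So the canonical bundle of $Z_1$ has a smooth nowhere zero section $\Omega$. On a neighborhood $U'_a$ of $H$, the form $\omega\wedge d\tau$ is another such section. Their ratio has a logarithm, because $H^1(U'_a)=H^1(\Sigma)=0$. Cutting off this logarithm, we may assume that $\Omega=\omega\wedge d\tau$ on a smaller invariant neighborhood of $H$. By (\ref{eq:local}), near $H'_j$ we then have
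\[
\Omega=\psi\bigl(u_j+\xi'_1\tau'^{\,d_j+2}\bigr)\,\tau'^{\,d_j}\,d\xi'_1\wedge d\tau'\wedge d\xi'_2.
\]
Hence $\Omega$ extends to a smooth section of the canonical bundle of $Z$. It is holomorphic near $H'_j$, vanishes there to order $d_j$, and has no other zeros. This gives (ii).
\end{proof}

The manifold $M$ thus has all the properties stated in Theorem \ref{thm:examples}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let an almost contact structure on $M$ be given, with first Chern class $c$, and orient $M$ by it. By Theorem \ref{thm:topology}, we have $H_2(M)\simeq\bZ^b\oplus G\oplus G$ for some $b$ and $G$. Choose a basis of $H^2(M)\simeq\bZ^b$ in which $c=(-d_1,\dots,-d_b)$ with all $d_j\ge0$. Let $M'$ be the manifold which Theorem \ref{thm:examples} gives for these data, oriented by its normal structure, and let $c'$ be the first Chern class of that structure.

By Theorem \ref{thm:topology}(i), there is an isomorphism $H_2(M)\to H_2(M')$ which preserves the linking forms and pulls $c'$ back to $c$. It preserves $w_2$, since $w_2$ is the reduction of the first Chern class. By Theorem \ref{thm:topology}(ii), it comes from an orientation preserving diffeomorphism. The pull-back of the normal structure of $M'$ is then homotopic to the given structure by Theorem \ref{thm:topology}(iii). The last assertion also follows from Theorem \ref{thm:topology}(iii).
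\end{proof}

\subsection{On complex structures on products}

\begin{proof}[Proof of Corollary \ref{cor:main}]
If a product $X\times M$ is almost complex, then $TM$ is stably complex. So $w_2(M)$ has an integral lift and $W_3(M)=0$. Conversely, if $W_3(M)=0$, then $M$ has a normal almost contact structure by Theorem \ref{thm:main}. So does $S^{2k+1}$, which is the base of the cylinder $\bC^{k+1}\setminus\{0\}$. Morimoto's theorem \cite{Mor} now gives (ii) and (iii).

For (i), let $J$ be an almost complex structure on $S^1\times M$. It induces an almost contact structure on $M$, which we deform to a normal one. The latter defines a complex structure $J'$ on $(\bR/\bZ)\times M$ with the same orientation as $J$. Restriction identifies $H^2(S^1\times M)$ with the torsion free group $H^2(M)$, so $c_1(J')=c_1(J)$. On an oriented $6$-manifold with no $2$-torsion in $H^2$, the first Chern class determines an almost complex structure up to homotopy (cf.\ \cite[Theorem 9]{Wal}). Hence $J'$ is homotopic to $J$.
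\end{proof}

\begin{rem}
The flow of $R$ on the base of a smooth cylinder is transversely holomorphic, since its local orbit spaces are those of $\Phi$. Conversely, a non-singular transversely holomorphic flow gives an almost contact structure. Thus a closed simply connected $5$-manifold carries such a flow if and only if $W_3=0$.
\end{rem}

\begin{rem}
In Theorem \ref{thm:main}, one cannot ask in addition that $R$ preserve a Riemannian metric. The closure of its flow would then be a torus acting without fixed points, and a general circle in this torus would have no fixed points either. By Koll\'ar's theorem \cite{Kol}, this is impossible when $H_2(M)\simeq(\bZ/p)^2\oplus(\bZ/p^2)^2$.
\end{rem}

\end{document}
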